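\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{{\em Proof.}}{\qquad$\Box$\medskip}
\newcommand{\leb}{\ensuremath{leb}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\trap}{\mathcal{T}_\epsilon}

\title{Escape dynamics and stochastic instability for an exponentially mixing, nonuniformly expanding map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether nonuniform expansion and exponential mixing force a smooth map to be stable under small noise, and show that they do not. We construct a $C^\infty$ local diffeomorphism of the four-torus which is nonuniformly expanding with exponential tails. Its absolutely continuous invariant measure (ACIM) is equivalent to Lebesgue measure, attracts H\"older densities exponentially fast, and has exponential decay of correlations. Nevertheless, every zero-noise limit is supported on a compact set of Lebesgue measure zero. The same map works for a wide class of additive noises, including all nondegenerate Gaussian and uniform ones. The proof treats a neighbourhood of a heteroclinic cycle as an open system. Unperturbed orbits escape from it at an exponential rate. Noise cuts off their longest sojourns near the saddles, and this turns the neighbourhood into a metastable set.
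\end{abstract}

\noindent{\em Keywords:\/} Stochastic stability, nonuniformly expanding maps, escape rate, metastability, Perron-Frobenius operators\newline

\noindent 2020 MSC numbers: 37D25, 37H30, 37C30, 37C40

\section{Introduction}

Let $T$ be a map of a torus with a unique absolutely continuous invariant probability measure (ACIM) $\mu$. Adding an independent error of size $\eps$ at each iteration produces a Markov chain, and $T$ is called \emph{stochastically stable} if the stationary measures of this chain converge weakly to $\mu$ as $\eps\to0$. When $T$ is uniformly expanding, one spectral property of the Perron-Frobenius operator $\p$ accounts both for exponential decay of correlations and for stochastic stability \cite{BY93,KL99}. Stability is also known for uniformly hyperbolic attractors \cite{Kif88,You86}, for large classes of interval maps with critical points \cite{BV96,She13}, and for H\'enon-like attractors \cite{BeV06}.

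In higher dimensions, a general setting for ACIMs was introduced by Alves, Bonatti and Viana \cite{ABV00}. A $C^2$ local diffeomorphism is \emph{nonuniformly expanding} if, for some $c>0$ and Lebesgue almost every $y$,
\begin{equation}\tag{NUE}
\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\log\|DT(T^jy)^{-1}\|\le -c .
\end{equation}
Such maps have finitely many ergodic ACIMs. Gou\"ezel \cite{Gou06} showed that exponential tails in (NUE) lead to Young towers with exponential tails. Stochastic stability was established by Alves and Ara\'ujo \cite{AA03}, and in the $L^1$ sense by Alves and Vilarinho \cite{AV13}. Both theorems assume that the \emph{random} orbits are nonuniformly expanding, with tails controlled uniformly in $\eps$.

Hypotheses on the unperturbed system alone suffice in several special situations. Ara\'ujo and Tahzibi \cite{AT05} studied maps that expand except at finitely many points, and Shen and van Strien \cite{SvS13} proved stability of the ACIM of Pomeau-Manneville maps. Cowieson and Young \cite{CY05} related zero-noise limits to the entropy formula. Mi \cite{Mi20} treated partially hyperbolic diffeomorphisms with mostly expanding and contracting centres, and Qi, Shen and Yi \cite{QSY25} treated conservative systems with a positive, mildly regular invariant density. In the other direction, Keller \cite{Kel82} and Blank and Keller \cite{BK97} found unstable piecewise expanding maps. Their examples depend on periodic turning points, where the map is not smooth, and on the choice of perturbation.

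To our knowledge it has remained open whether the assumptions on random orbits in \cite{AA03,AV13} can be dropped. That is, must a smooth nonuniformly expanding map be stable under ordinary additive noise, at least if it mixes exponentially fast? Theorem~\ref{th.main} answers this question in the negative.

Our approach comes from the work of Froyland, Murray and Stancevic \cite{FMS11} on intermittent maps. They model a small perturbation by cutting off the longest sojourns near a fixed point. They then regard a neighbourhood of that point and its complement as two open systems, and explain the perturbed dynamics by the rates at which mass passes between them. We apply this idea to a heteroclinic cycle. Unperturbed sojourn times near the saddles of an attracting cycle grow geometrically, as in Bowen's example \cite{Tak94}, whereas noise limits them to order $\log(1/\eps)$ \cite{Kif81,SH90}. It is known that this can change the route taken through a heteroclinic network \cite{ASK03,Bak11}. Here we use it to reverse the stability of a direction transverse to the cycle.

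The results fall into three parts.

\paragraph{The open system.}
We construct a flow in a three-dimensional box, containing the cycle, which almost every orbit leaves. Although the saddles contract volume, an orbit which leaves at time $t$ has by then expanded volume by a factor exponential in $t$ (Lemma~\ref{lem.jac}).

\paragraph{The closed system.}
A small copy of the box is inserted into a uniformly expanding map of $\T^4$. Operator renewal equations, as in Sarig \cite{Sar02}, show that the resulting map mixes exponentially and satisfies (NUE) with exponential tails (Theorem~\ref{th.closed}).

\paragraph{The effect of noise.}
With noise, a neighbourhood of the cycle becomes almost-invariant (Lemma~\ref{lem.exit}). We bound the flux into it from below using nearly horizontal curves, a device taken from Viana \cite{Via97} (Lemma~\ref{lem.entry}). Balancing entrance and exit shows that a fixed open set loses all its stationary mass as $\eps\to0$ (Theorem~\ref{th.noise}).

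\paragraph{Outline of the paper.}
Section~\ref{sec.maps} defines the maps and the noise. Section~\ref{sec.model} states the main theorem and motivates it with a two-state model. The unperturbed map is analysed in Section~\ref{sec.acim}, and its stationary measures in Section~\ref{sec.noise}.

\section{A family of covering maps and their stationary measures}\label{sec.maps}

We write \leb\ for Lebesgue measure and $\T=\R/\mathbb{Z}$. Points of $\T^4$ are written $(\theta,z)$, where $z=(x,p)\in\T\times\T^2$. There are three parameters, chosen in this order: a large integer $m$, a small $\delta>0$, and a large integer $M\ge m$. The letters $C,c$ denote positive constants which may change from line to line.

\subsection*{A heteroclinic cycle}

For $|k|\le\frac12$ let $Y_k$ be the vector field on the sphere $u^2+v^2+w^2=1$ given by
\begin{equation}\tag{Y}
\dot u=uv(1-kv),\qquad \dot v=w^2(1+kv)-u^2(1-kv),\qquad \dot w=-wv(1+kv).
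\end{equation}
Put $H=|uw|$. The field is tangent to every sphere about the origin, so its divergence on the unit sphere equals its divergence in $\R^3$. Thus
\begin{equation}\label{eq.H}
\dot H=-2kv^2H,\qquad \operatorname{div}Y_k=-2kv^2+k(1-v^2).
\end{equation}
The set $\Gamma=\{H=0\}$ consists of the equilibria $P=(0,1,0)$ and $Q=(0,-1,0)$ and four connecting orbits. On the two connections in $\{w=0\}$ the function $v$ strictly decreases, and on the two in $\{u=0\}$ it strictly increases. For $k=\frac12$ both equilibria are saddles with exponents $\frac12$ and $-\frac32$.

By stereographic projection from $(2^{-1/2},0,2^{-1/2})$ we regard $u,v,w,H$ and $Y_k$ as defined on $\R^2$. The sets
\[
N=\{H\le1/200\}\subset N'=\{H\le1/100\}
\]
are compact in $\R^2$. Spherical and planar area are comparable on $N'$.

\subsection*{The local model}

Set $a=10^{-5}$ and $g=v-v^2/4$, so that $g(P)=\frac34$, $g(Q)=-\frac54$ and $|g|\le\frac54$. Let $f$ be a smooth even function which vanishes on $[0,\frac14]$, is nondecreasing on $[0,1]$, and has $f(1)=1$. Choose a smooth function $V(x,p)$, odd in $x$ and positive for $x\in[1,2]\cup[4,5]$, such that
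\[
V(x,p)=\begin{cases}
x\,(a\,g(p)+f(x)),&0\le x\le1,\\
(x-3)^2,&2\le x\le4,\\
x\log m,&x\ge5.
\end{cases}
\]
Let $k:\R\to[-\frac12,\frac12]$ be smooth and even, equal to $\frac12$ on $[0,1]$ and to $-\frac12$ on $[2,\infty)$. We also fix three smooth cut-off functions with values in $[0,1]$:
\begin{itemize}
\item $\chi_1(p)$ equals $1$ on $N$ and vanishes outside $N'$;
\item $\chi_2(p)$ equals $1$ on a neighbourhood of $N'$ and is supported in a disc $\{|p|<R\}$;
\item $\chi_3(x)$ is even, equals $1$ for $|x|\le4$, and vanishes for $|x|\ge5$.
\end{itemize}
The local model is the flow on $\R\times\R^2$ defined by
\begin{equation}\tag{X}
\dot x=\chi_1V+(1-\chi_1)\,x\log m,\qquad
\dot p=\chi_2\chi_3\,Y_{k(x)}(p)+(1-\chi_2\chi_3)\,p\log2 .
\end{equation}
For $|x|\le1$ the second equation involves neither $x$ nor $m$. We take $m$ so large that the divergence of (X) is at least $1$ on $\{|x|\le1,\ p\notin N'\}$.

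Outside the box $B=[-5,5]\times\{|p|\le R\}$ the field is linear, and an orbit which leaves $B$ never returns. Hence the time-one map $G$ is a diffeomorphism of $\R^3$ which agrees outside $B$ with $A=\operatorname{diag}(m,2,2)$. In particular $G(B)=A(B)$. Write $G_\delta(z)=\delta G(z/\delta)$.

\subsection*{The map on the torus}

Fix a smooth $b:\T^2\to[0,1]$ which vanishes for $|p|\le\frac14$ and equals $1$ near $p_*=(\frac12,\frac12)$. Put
\[
T_0(\theta,x,p)=(M\theta,\ mx+b(p)\sin2\pi\theta,\ 2p).
\]
This covering map has constant Jacobian, so it preserves \leb. For $m$ large and all $M\ge m$ it satisfies $\|DT_0^{-1}\|\le\frac23$. We alter it in the thin tube $\Omega=\T\times\delta B$:
\begin{equation}\tag{T}
T(\theta,z)=\begin{cases}(M\theta,G_\delta(z)),&(\theta,z)\in\Omega,\\ T_0(\theta,z),&\text{otherwise.}\end{cases}
\end{equation}
For small $\delta$ the first formula holds on a neighbourhood of $\Omega$, so $T$ is a $C^\infty$ local diffeomorphism. Both $\|DT^{-1}\|$ and the derivative of $T$ with respect to $z$ are bounded independently of $\delta$ and $M$.

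\subsection*{Noise, stationary measures and zero-noise limits}

Let $\xi_1,\xi_2,\dots$ be independent copies of a random vector $\xi\in\R^4$ satisfying
\begin{itemize}
\item[(N)] $\mathbb{E}|\xi|<\infty$, and $\xi$ has a bounded density which is bounded away from zero on some ball.
\end{itemize}
Nondegenerate Gaussian laws and uniform laws on balls or cubes satisfy (N). The perturbed dynamics is the Markov chain
\begin{equation}\label{eq.chain}
Z_{n+1}=T(Z_n)+\eps\,\xi_{n+1}\pmod{\mathbb{Z}^4}.
\end{equation}
This is a Feller chain on a compact space, so it has stationary probability measures. We let $\mu_\eps$ denote any one of them. A \emph{zero-noise limit} is a weak accumulation point of $\mu_\eps$ as $\eps\to0$. By continuity of $T$, every zero-noise limit is $T$-invariant.

\section{Small noise, metastability, and a two-state model}\label{sec.model}

\begin{theorem}\label{th.main}
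If $m$ is sufficiently large, then $\delta$ sufficiently small, and then $M$ sufficiently large, the $C^\infty$ local diffeomorphism $T$ has the following properties, for some $C,c>0$ and $\eta\in(0,1)$.
\begin{enumerate}
\item For every $n\ge1$,
\[
\leb\Big\{y:\ \sum_{j=0}^{n-1}\log\|DT(T^jy)^{-1}\|>-n/3\Big\}\le Ce^{-cn}.
\]
In particular $T$ satisfies {\rm(NUE)}.
\item $T$ has a unique ACIM $\mu$. Its density $h$ is bounded away from zero, and for all $\varphi\in C^\eta(\T^4)$ and $\psi\in L^\infty$,
\begin{align*}
\Big\|\p^n\varphi-h\int\varphi\,d(\leb)\Big\|_{L^1}&\le Ce^{-cn}\|\varphi\|_{C^\eta},\\
\Big|\int\varphi\cdot\psi\circ T^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|&\le Ce^{-cn}\|\varphi\|_{C^\eta}\|\psi\|_{L^\infty}.
\end{align*}
\item There is a nonempty open set $U$ such that $\mu_\eps(U)=\mathcal{O}(\eps^{1/400})$ for every noise satisfying {\rm(N)}. All zero-noise limits are supported on one compact set of Lebesgue measure zero, and are therefore singular with respect to $\mu$.
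\end{enumerate}
\end{theorem}

The rest of this section is motivation, and is not used in the proofs.

\paragraph{Escape without noise.}
Consider an orbit of (X) near $\{0\}\times\Gamma$. A sojourn of length $t$ multiplies $x$ by about $e^{3at/4}$ at $P$, and by about $e^{-5at/4}$ at $Q$. Each sojourn is about three times as long as the previous one. A sojourn of length $t$ at $Q$ and the next one at $P$ therefore multiply $x$ by about $e^{at}$, and the orbit escapes. It then waits near $|x|=3$, where $\Gamma$ is repelling, until it has recovered the volume lost at the saddles.

\paragraph{Escape with noise.}
Noise stops the orbit from following the stable curve of a saddle more closely than about $\eps$. Both sojourn times saturate at about $2\log(1/\eps)$, so one turn multiplies $x$ by about $\eps^a$. The orbit is now drawn towards the plane $x=0$.

\subsection*{A two-state model}
Let the first state consist of the points near the cycle with $|x|\le\eps^{1/400}$, and let the second be the rest of the torus. Consider the transition matrix
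\[
\begin{pmatrix}1-\mathsf{a}_\eps&\mathsf{a}_\eps\\ \mathsf{b}_\eps&1-\mathsf{b}_\eps\end{pmatrix}.
\]
Leaving the first state for good requires an unusually long sojourn or an unusually large error, which suggests $\mathsf{a}_\eps\lesssim\eps^{1/200}$. The volume of the first state suggests $\mathsf{b}_\eps\gtrsim\eps^{1/400}$. The second state then has stationary mass $\mathsf{a}_\eps/(\mathsf{a}_\eps+\mathsf{b}_\eps)\lesssim\eps^{1/400}$. Section~\ref{sec.noise} proves this balance, with the entrance rate estimated from the open set $U$.

\section{Escape, renewal and the ACIM}\label{sec.acim}

\subsection{Escape from the box}

\begin{lemma}\label{lem.avg}
For each $\gamma>0$ there is $C_\gamma$ such that every orbit segment of $Y_{\pm1/2}$ which has duration $t$ and lies in $N'$ satisfies $\int_0^t(1-v^2)\le\gamma t+C_\gamma$.
\end{lemma}

\begin{proof}
Otherwise, the empirical measures of a sequence of increasingly long segments converge to an invariant probability measure on $N'$ for which $1-v^2$ has integral at least $\gamma$. By \eqref{eq.H}, $H$ is monotone along orbits, hence constant along recurrent ones. So a recurrent orbit has $H=0$ or $v\equiv0$. In the second case $u^2=w^2$ and $H=\frac12$, which is impossible in $N'$. The only recurrent points of $\Gamma$ are $P$ and $Q$, where $v^2=1$. This contradicts the Poincar\'e recurrence theorem.
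\end{proof}

In particular, along such a segment with $H>0$, the function $\log H$ changes by at least $t/2-C$. Segments contained in $N'\setminus N$ therefore have bounded duration.

\begin{lemma}\label{lem.time}
Suppose that an orbit of {\rm(X)} lies in $\{0<|x|\le1,\ p\in N\setminus\Gamma\}$ during $[0,t]$. Then $t\le C(1+E)$, where $E=-\log|x(0)|-\log H(p(0))$.
\end{lemma}

\begin{proof}
Put $\alpha=-\log|u|$, $\beta=-\log|w|$ and $D=\alpha+\beta=-\log H$. These are nonnegative, and since $k=\frac12$,
\[
\dot\alpha=-v+\tfrac12v^2,\qquad \dot\beta=v+\tfrac12v^2,\qquad \dot D=v^2,\qquad \dot\beta-3\dot\alpha=4g .
\]
In $N\cap\{|v|\le\frac12\}$ one of $u^2,w^2$ is less than $10^{-3}$ and the other exceeds $0.74$. Hence $|\dot v|\ge\frac12$ there, and this band is crossed monotonically in time at most $2$. We have $\dot\alpha\le-\frac38$ on $\{v\ge\frac12\}$ and $\dot\beta\le-\frac38$ on $\{v\le-\frac12\}$. So a stay in either of these regions lasts at most three times the value of $D$ at its start. Call a time at which $v=0$ and $\dot v<0$ a \emph{descent}. Since $\dot D\le1$, the first descent after any time $t'$ occurs within a further time $C(1+D(t'))$.

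Let $t'\le t$ be a descent. Then $u(t')^2\ge\frac12$, so $(\beta-3\alpha)(t')\ge D(t')-2$. Also $(\beta-3\alpha)(0)\le D(0)$. Using $\frac{d}{dt}\log|x|\ge ag$ and Lemma~\ref{lem.avg},
\[
0\ge\log|x(t')|\ge\log|x(0)|+\tfrac a4\big(D(t')-D(0)-2\big)\ge-E+\tfrac a8t'-C .
\]
Thus $t'\le C(1+E)$. Now take $t'$ to be the last descent in $[0,t]$, or $0$ if there is none. Then $t-t'\le C(1+D(t'))\le C(1+E+t')$.
\end{proof}

\begin{lemma}\label{lem.jac}
Almost every orbit of {\rm(X)} leaves $B$. There are $C$ and $\kappa\in(0,1)$ such that
\[
\det DG^n(z)\ge C^{-1}e^{\kappa n}\qquad\text{whenever }n\ge0\text{ and }G^n(z)\notin B .
\]
\end{lemma}

\begin{proof}
By symmetry assume $x\ge0$. We have $\dot x\ge0$ for $x\ge1$, and $\dot x$ is bounded away from zero for $x\in[1,2]\cup[4,5]$. While $x\le1$, the function $H$ is nonincreasing on a neighbourhood of $N'$. While $2\le x\le4$ it is nondecreasing there, and $\dot x=x\log m$ once $p\notin N'$. By the remark after Lemma~\ref{lem.avg}, the time spent by an orbit in $B$ consists of a set of bounded total length together with at most three intervals, in the following order:
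\[
\text{(I) } x\le1,\ p\notin N';\qquad
\text{(II) } x\le1,\ p\in N;\qquad
\text{(III) } 2\le x\le4,\ p\in N .
\]
If (I) is infinite then $x=0$. If (II) is infinite then $xH=0$, by Lemma~\ref{lem.time}. If (III) is infinite then $H=0$, by Lemma~\ref{lem.avg}. So a point which never leaves $B$ is mapped into the null set $\{xH=0\}$ by some iterate of $G$. This proves the first assertion.

Now take an orbit which leaves $B$. Let $t_1,t_2,t_3$ be the lengths of the three intervals, and let $J_1,J_2,J_3$ be the integrals of the divergence of (X) over them. The divergence is bounded, and equals $\log4m$ outside $B$. By Liouville's formula it suffices to show that $\sum J_i\ge\kappa\sum t_i-C$. We may compute $J_2$ and $J_3$ with spherical area, at the cost of a bounded error.

The choice of $m$ gives $J_1\ge t_1$.

On (III) the equations decouple. For $\dot x=(x-3)^2$ and $x(0)\ge2$, the derivative of $x(t)$ with respect to $x(0)$ is $(1-(x(0)-3)t)^{-2}\ge(1+t)^{-2}$. Also $\operatorname{div}Y_{-1/2}=1-\frac32(1-v^2)$. Hence Lemma~\ref{lem.avg} gives, for every $\gamma>0$,
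\begin{equation}\label{eq.J3}
J_3\ge(1-\gamma)t_3-C'_\gamma .
\end{equation}
This finishes the proof if (II) is absent.

Suppose that (II) is present. The coordinate $x$ cannot cross $3$ while $p\in N$. Since the orbit leaves $B$, we must have $xH>0$ on (II), and (II) ends at $x=1$. Let $E$ be the value of $-\log(xH)$ at its beginning, and let $D_1$ be the value of $-\log H$ at its end. On (II),
\[
\partial_xV=V/x+xf'(x)\ge\tfrac{d}{dt}\log x,\qquad \operatorname{div}Y_{1/2}\ge-v^2=\tfrac{d}{dt}\log H .
\]
Thus $J_2\ge E-D_1-C$. By Lemma~\ref{lem.time} and $D_1\le E+t_2$, there is $C_1\ge1$ with $t_2,D_1\le C_1(1+E)$.

After (II), the point $p$ must leave $N$ before the orbit can leave $B$. Since $|\frac{d}{dt}\log H|\le1$, this takes time at least $D_1-\log200$. All but a bounded part of that time belongs to (III), so $t_3\ge D_1-C$. Taking $\gamma=1/(4C_1)$ in \eqref{eq.J3},
\[
J_2+J_3\ge E-D_1+(1-2\gamma)D_1+\gamma t_3-C\ge\tfrac12E+\gamma t_3-C\ge\gamma(t_2+t_3)-C .
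\]
\end{proof}

\subsection{Conditional operators and the renewal equation}

Let $r_0=1/(10m)$. Fix a smooth function $\chi(z)\in[0,1]$ which equals $1$ for $|z|\le r_0/2$ and vanishes for $|z|\ge r_0$. Assume that $2\delta B\subset\{|z|<r_0/2\}$. On $\{|z|\le r_0\}$ we have $T(\theta,z)=(M\theta,G_\delta z)$ and $|G_\delta z|\le\frac1{10}$, so there we may treat $z$ as a point of $\R^3$.

To count visits to $\Omega$, fix a smooth $\omega_1:\R^3\to[0,1]$, equal to $1$ on $B$ and supported in $2B$, and put $\omega(z)=\omega_1(z/\delta)$. For $s\in\{0,\kappa/4\}$ define $\mathcal{L}_s\varphi=\p(e^{s\omega}\varphi)$. Let $\p_0$ be the Perron-Frobenius operator of $T_0$, and introduce the conditional operators
\[
\I\varphi=\mathcal{L}_s(\chi\varphi),\qquad \I_0\varphi=\p_0(\chi\varphi),\qquad \K\varphi=\p_0((1-\chi)\varphi).
\]
Then $\mathcal{L}_s=\I+\K$ and $\p_0=\I_0+\K$. For $n\ge1$ put
\[
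R_n=\K\I^{n-1},\qquad R_n^0=\K\I_0^{n-1}.
\]

\begin{lemma}\label{lem.R}
There are $\eta\in(0,1)$ and $C$, independent of $\delta$ and $M$, such that
\[
\|R_n\|_{C^\eta}+\|R^0_n\|_{C^\eta}\le Ce^{-\kappa n/2},\qquad
\|\I^n\varphi\|_{L^1}\le Ce^{-3\kappa n/4}\|\varphi\|_{L^\infty}.
\]
Moreover $R_n=R_n^0$ for $n\le n_\delta$, where $n_\delta$ does not depend on $M$ and tends to infinity as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal{M}$ be the Perron-Frobenius operator of $\theta\mapsto M\theta$, acting on the first variable. Neither $\mathcal{M}$ nor $\p_0$ increases H\"older norms. We have
\[
\big((1-\chi)\,\I^n\varphi\big)(\theta,z)=W_n(z)\,(\mathcal{M}^n\varphi)(\theta,G_\delta^{-n}z)\qquad(n\ge1),
\]
where
\[
W_n=(1-\chi)\,\det DG_\delta^{-n}\,\prod_{j=1}^n(\chi e^{s\omega})\circ G_\delta^{-j}
\]
is supported in $\{r_0/2\le|z|\le\frac1{10}\}$. Let $n_\delta$ be the largest integer with $m^{-n_\delta}r_0/2>\delta\max_{2B}|z|$. The first $n_\delta$ backward iterates of this shell miss $2\delta B$, which proves the last assertion.

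Let $n>n_\delta$, so that $\delta^{-1}\le Cm^n$. By the chain rule, $G_\delta^{-n}$ and $W_n$ have Lipschitz constants at most $C^n$ and $C^n\delta^{-1}$ respectively. Both are therefore at most $C_2^n$, with $C_2$ independent of $\delta$. By Lemma~\ref{lem.jac}, $\sup W_n\le Ce^{-3\kappa n/4}$. The $\eta$-H\"older constant of $W_n$ is at most $(2\sup W_n)^{1-\eta}C_2^{\eta n}$, and so
\[
\|R_{n+1}\|_{C^\eta}\le Ce^{-3(1-\eta)\kappa n/4}\,C_2^{\eta n}\le Ce^{-\kappa n/2}
\]
if $\eta$ is small. The same calculation, with $A$ in place of $G_\delta$ and $s=0$, bounds $R^0_n$ for all $n$. This also covers $R_{n+1}=R^0_{n+1}$ for $n\le n_\delta$.

Finally, almost every point whose first $n$ positions lie in $\{|z|\le r_0\}$ is mapped by some $G_\delta^j$, $j\ge n$, into $\{r_0<|z|\le\frac1{10}\}$. By Lemma~\ref{lem.jac} these points have measure at most $C\sum_{j\ge n}e^{-\kappa j}$. The weight contributes a factor at most $e^{sn}$, which gives the $L^1$ bound.
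\end{proof}

Fix $r>1$ with $r<e^{\kappa/4}$ and $r(2/3)^\eta<1$.

\begin{lemma}\label{lem.renewal}
For small $\delta$ there are $\zeta_s\in\mathbb{C}$, $q_s\in C^\eta$ and a bounded linear functional $\ell_s$ on $C^\eta$ such that
\begin{equation}\label{eq.expansion}
\Big\|\mathcal{L}_s^n\varphi-\zeta_s^{-n}\ell_s(\varphi)\sum_{j\ge0}\zeta_s^j\,\I^jq_s\Big\|_{L^1}\le Cr^{-n}\|\varphi\|_{C^\eta}.
\end{equation}
As $\delta\to0$ we have $\zeta_s\to1$ and $\|q_s-(1-\I_01)\|_{C^\eta}\to0$, uniformly in $M$. If $\zeta_s$ is real then so is $q_s$.
\end{lemma}

\begin{proof}
Put $\varphi_0=\varphi$ and $\varphi_n=\K\mathcal{L}_s^{n-1}\varphi$ for $n\ge1$. By induction,
\begin{equation}\label{eq.renewal}
\mathcal{L}_s^n\varphi=\sum_{j=0}^n\I^j\varphi_{n-j},\qquad \varphi_n=\sum_{j=1}^nR_j\varphi_{n-j}\quad(n\ge1).
\end{equation}
Let $R(\zeta)=\sum\zeta^nR_n$ and $R^0(\zeta)=\sum\zeta^nR_n^0$. Then $\sum\zeta^n\varphi_n=(I-R(\zeta))^{-1}\varphi$ for small $|\zeta|$. Telescoping gives $(I-R^0(\zeta))(I-\zeta\I_0)=I-\zeta\p_0$. Hence
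\[
(I-R(\zeta))(I-\zeta\I_0)=I-\zeta\p_0-\mathcal{E}(\zeta),\qquad \mathcal{E}(\zeta)=(R(\zeta)-R^0(\zeta))(I-\zeta\I_0).
\]
By Lemma~\ref{lem.R}, $\mathcal{E}$ is analytic near the closed disc $|\zeta|\le r$. Its norm on $C^\eta$ tends to zero as $\delta\to0$, uniformly on this disc and in $M$.

Write $\p_0=\Pi+\mathcal{N}$, where $\Pi\varphi=\int\varphi\,d(\leb)$. The inverse branches of $T_0$ have equal weights and contract by $\frac23$. So $\|\mathcal{N}^n\|_{C^\eta}\le C(2/3)^{\eta n}$, and $\mathcal{N}1=0$. Therefore $\mathcal{B}(\zeta)=I-\zeta\mathcal{N}-\mathcal{E}(\zeta)$ is invertible on the disc when $\delta$ is small. Since $\Pi$ has rank one,
\[
(\mathcal{B}-\zeta\Pi)^{-1}=\mathcal{B}^{-1}+\frac{\zeta\,\mathcal{B}^{-1}\Pi\,\mathcal{B}^{-1}}{d(\zeta)},\qquad
d(\zeta)=1-\zeta\int\mathcal{B}(\zeta)^{-1}1\,d(\leb),
\]
wherever $d(\zeta)\ne0$. As $\delta\to0$, $d(\zeta)$ tends uniformly to $1-\zeta$. By Rouch\'e's theorem $d$ has exactly one zero $\zeta_s$ in the closed disc. This zero is simple and tends to $1$.

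It follows that $\sum\zeta^n\varphi_n=(I-\zeta\I_0)(\mathcal{B}-\zeta\Pi)^{-1}\varphi$ extends across the closed disc, with at most a simple pole at $\zeta_s$. The residue is a multiple of
\[
q_s=(I-\zeta_s\I_0)\,\mathcal{B}(\zeta_s)^{-1}1,
\]
which has the stated properties. Cauchy's formula on $|\zeta|=r$ gives
\[
\|\varphi_n-\zeta_s^{-n}\ell_s(\varphi)\,q_s\|_{C^\eta}\le Cr^{-n}\|\varphi\|_{C^\eta}.
\]
Insert this in the first identity of \eqref{eq.renewal} and use the $L^1$ bound of Lemma~\ref{lem.R}.
\end{proof}

\subsection{Exponential mixing and nonuniform expansion}

\begin{theorem}\label{th.closed}
Parts 1 and 2 of Theorem~\ref{th.main} hold for all sufficiently small $\delta$ and all $M\ge m$.
\end{theorem}

\begin{proof}
\emph{1.} The norm $\|DT^{-1}\|$ is at most $\frac23$ outside $\Omega$ and is uniformly bounded on $\Omega$. Also $\log\frac23<-\frac13$. So there is $t>0$, independent of $\delta$ and $M$, such that each point of the set in part 1 visits $\Omega$ at least $tn$ times before time $n$. Take $s=\kappa/4$. By Markov's inequality and \eqref{eq.expansion}, the set has measure at most
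\[
e^{-stn}\int\exp\Big(s\sum_{j<n}\omega\circ T^j\Big)d(\leb)=e^{-stn}\int\mathcal{L}_s^n1\,d(\leb)\le Ce^{-stn}|\zeta_s|^{-n}.
\]
For small $\delta$ this is at most $Ce^{-stn/2}$. The Borel-Cantelli lemma gives (NUE).

\emph{2.} Take $s=0$, so that $\mathcal{L}_s=\p$ preserves integrals. Integrating \eqref{eq.expansion} with $\varphi=1$ shows that $\zeta_0=1$. Since $\I_01\le1/(4m)$, we have $q_0\ge\frac12$ for small $\delta$. Let $h$ be the normalisation of $\sum_j\I^jq_0$. It is a probability density bounded away from zero. Integrating \eqref{eq.expansion} for general $\varphi$ identifies $\ell_0$, and gives the first estimate of part 2. In particular $\p h=h$. As $C^\eta$ is dense in $L^1$, the iterates of every probability density converge to $h$, so the ACIM is unique.

Let $h_J$ be the sum of the terms with $j\le J$ in the series for $h$. Then $\|h-h_J\|_{L^1}\le Ce^{-3\kappa J/4}$. Since $\I$ is bounded on $C^\eta$, also $\|h_J\|_{C^\eta}\le C_3^{J+1}$ for some $C_3$. Applying the first estimate to $\varphi h_J$,
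\[
\Big\|\p^n(\varphi h)-h\int\varphi\,d\mu\Big\|_{L^1}\le C\big(e^{-3\kappa J/4}+r^{-n}C_3^{J}\big)\|\varphi\|_{C^\eta}.
\]
Taking $J$ to be the integer part of a small multiple of $n$ gives the second estimate.
\end{proof}

\section{On stationary measures}\label{sec.noise}

Throughout this section $\eps$ is small, and
\[
L=\log(1/\eps),\qquad n_\eps=\lceil160L\rceil,\qquad \sigma=1/400 .
\]
How small $\eps$ must be may depend on $T$ and on the law of $\xi$. The choice of $T$ does not depend on that law.

\subsection{Pseudo-orbits with truncated sojourns}

Let $S$ be the time-one map of the planar equation in (X) for $|x|\le1$. For $p\in N$, let $\bar g(p)$ be the integral of $g$ along the planar orbit of $p$ over $[0,1]$. Since $N$ is forward invariant,
\begin{equation}\label{eq.skew}
G(x,p)=(e^{a\bar g(p)}x,\ S(p))\qquad(|x|\le\tfrac18,\ p\in N).
\end{equation}
From (Y) we have $|\bar g|\le\frac54$ and $|w\circ S|\le e^{1/2}|w|$ on $N$.

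Fix $v_0<1$ so close to $1$ that the caps $C_P=\{v\ge v_0\}$ and $C_Q=\{v\le-v_0\}$ are round discs in $N$ with the following properties.
\begin{itemize}
\item[(C1)] $\bar g\le0.8$ and $|w\circ S|\le e^{-1}|w|$ on $C_P$, and $\bar g\le-1.2$ on $C_Q$.
\item[(C2)] Let $(d_1,d_2)$ denote the components of a vector in the expanding and contracting eigendirections of $DS(P)$. If $p,p'\in C_P$ and $p-p'$ lies in the cone $|d_2|\le|d_1|$, then so does $S(p)-S(p')$, and $|d_1|$ is multiplied by at least $e^{0.49}$.
\end{itemize}
Condition (C2) is possible because $C_P$ is convex and $DS(P)$ has eigenvalues $e^{1/2}$ and $e^{-3/2}$. A \emph{visit} of a sequence to a cap is a maximal block of consecutive terms in that cap.

\begin{lemma}\label{lem.pseudo}
There is a set $N_*=\{H\le h_*\}\subset N$, with $h_*>0$ depending only on $S$, such that the following holds for small $\eps$. Suppose that $p_0\in N_*$, that $|p_{j+1}-S(p_j)|\le\eps^{0.98}$ for $j<n_\eps$, and that every visit to $C_P$ has length at most $2.2L+1$. Then $p_j\in N_*$ for all $j\le n_\eps$, and
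\[
\sum_{j<n_\eps}\bar g(p_j)\le-2L .
\]
\end{lemma}

\begin{proof}
No orbit segment in $N$ has $v\equiv0$. By \eqref{eq.H} and compactness, $H\circ S\le(1-c)H$ on $N$. So for any fixed $h_*$ the sequence stays in $N_*$ when $\eps$ is small.

{\em Claim:\/} There are $n_0$ and $c_0>0$ such that, given any $n_1$, the following hold when $h_*$ and $\eps$ are small enough.
\begin{enumerate}
\item[(a)] At most $n_0$ consecutive terms lie outside the caps.
\item[(b)] A visit to one cap is followed by a visit to the other, which lasts at least $n_1$ steps, unless the sequence ends first.
\item[(c)] The first term after a visit to $C_Q$ satisfies $|w|\ge c_0$.
\end{enumerate}

{\em Proof of claim:\/} Each statement concerns boundedly many consecutive terms. As $h_*,\eps\to0$, such blocks accumulate only on $S$-orbits in $\Gamma$. Along a connection $v$ moves strictly monotonically from one pole to the other, which gives (a). The points $p\in\Gamma$ with $v(p)\le-v_0\le v(Sp)$ form a compact subset of the two connections in $\{u=0\}$. For these points $|w(Sp)|$ is bounded away from zero, and their orbits enter the interior of $C_P$ in bounded time and stay there. This gives (c), and (b) for exits from $C_Q$. Exits from $C_P$ are symmetric.

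Consider a complete turn. This consists of a visit to $C_P$ of length $t$, the next visit to $C_Q$, of length $t'$, and the passage following each visit. By (C1), $|w|\le e^{-t}+C\eps^{0.98}$ just after the visit to $C_P$. From then on we use $|w(p_{j+1})|\le e^{1/2}|w(p_j)|+C\eps^{0.98}$. By (a) and (c),
\[
c_0\le Ce^{(n_0+t')/2}\,(e^{-t}+\eps^{0.98}).
\]
Since $t\le2.2L+1$, it follows that
\[
t'\ge2\min(t,\,0.98L)-C\ge0.85\,t-C .
\]
The sum of $\bar g$ over the turn is therefore at most
\[
0.8\,t-1.2\,t'+\tfrac52n_0\le-0.05\,(t+t')+C_4,
\]
where $C_4$ does not depend on $n_1$, $h_*$ or $\eps$. Now fix $n_1\ge40C_4+2n_0$, and then fix $h_*$. By (b), the sum of $\bar g+\frac1{40}$ over each complete turn is nonpositive.

The terms outside complete turns include at most one visit to $C_P$, and at most $4n_0$ terms outside the caps. Hence
\[
\sum_{j<n_\eps}\Big(\bar g(p_j)+\frac1{40}\Big)\le0.825\,(2.2L+1)+C\le2L .
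\]
Since $n_\eps/40\ge4L$, the lemma follows.
\end{proof}

\subsection{Escape from the metastable set}

Define
\[
\trap=\{(\theta,\delta x,\delta p):\ |x|\le\eps^{\sigma},\ p\in N_*\}\subset\Omega .
\]

\begin{lemma}\label{lem.exit}
For small $\eps$ and every starting point $Z_0\in\trap$,
\[
\mathbb{P}\big(Z_j\in\Omega\text{ for all }j\le n_\eps,\text{ and }Z_{n_\eps}\in\trap\big)\ge1-\eps^{2\sigma}.
\]
\end{lemma}

\begin{proof}
Use the rescaled coordinates $(x,p)=z/\delta$, and write $\xi_j=(\xi_j^\theta,\xi_j^x,\xi_j^p)$. Starting from $(x_0,p_0)$, define an auxiliary planar chain for all times by $p_{j+1}=S(p_j)+\eps\delta^{-1}\xi^p_{j+1}$. We exclude two events.

The first is that $|\xi_j|>\eps^{-0.01}$ for some $j\le n_\eps$. By (N) this has probability at most $Cn_\eps\eps^{0.01}$.

The second is that, for some $1\le j\le n_\eps$, we have $|\xi_j|\le\eps^{-0.01}$ and $p_j,\dots,p_{j+t}\in C_P$, where $t=\lfloor2.2L\rfloor$. Fix $j$ and condition on all the noise except $\xi_j$. The later noise cancels in the difference of two trajectories. So by (C2), the values of $p_j$ for which $p_j,\dots,p_{j+t}\in C_P$ meet each line in the expanding direction in a set of diameter at most $Ce^{-0.49t}\le C\eps^{1.078}$. The corresponding values of $\xi_j$ thus meet each line in a fixed direction in a set of length at most $C\eps^{0.078}$. The other three coordinates of $\xi_j$ are at most $\eps^{-0.01}$ in modulus, and the density is bounded. By Fubini's theorem the second event has probability at most $Cn_\eps\eps^{0.048}$.

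For small $\eps$ the two probabilities add up to less than $\eps^{0.005}=\eps^{2\sigma}$. Outside these events Lemma~\ref{lem.pseudo} applies to $(p_j)$. Define
\[
x_{j+1}=e^{a\bar g(p_j)}x_j+\eps\delta^{-1}\xi^x_{j+1}.
\]
Any product of at most $n_\eps$ of the multipliers is bounded by $e^{5an_\eps/4}\le2\eps^{-0.002}$. As $\sigma=0.0025$,
\[
|x_j|\le2\eps^{-0.002}(\eps^\sigma+n_\eps\eps^{0.98})\le\tfrac18\qquad(j\le n_\eps).
\]
By \eqref{eq.skew} and induction, $(x_j,p_j)$ are the rescaled coordinates of the actual chain $Z_j$, which therefore stays in $\Omega$. By Lemma~\ref{lem.pseudo} the product of all $n_\eps$ multipliers is at most $\eps^{2a}$. Hence
\[
|x_{n_\eps}|\le\eps^{2a}\eps^\sigma+2n_\eps\eps^{0.978}\le\eps^\sigma .
\]
\end{proof}

\subsection{Entrance to the metastable set}

Choose $\rho>0$ so that $N_*$ contains the closed disc of radius $3\rho$ about $P\in\R^2$. Put $\tau=\delta\rho/2$ and
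\[
U=\{(\theta,x,p)\in\T^4:\ |p-p_*-\delta P/2|<\tau\}.
\]
We fix $\delta$ small enough for Theorem~\ref{th.closed}, and so that $m\tau\le1$ and $b=1$ within distance $2\tau$ of $p_*+\delta P/2$.

Let $\Lambda$ bound the derivative of $T$ with respect to $z$, and fix any $M\ge\max(m,\Lambda+2\pi/\tau)$. Call a curve \emph{admissible} if it lifts to the graph of a $\tau$-Lipschitz function $\theta\mapsto z(\theta)$ over a real interval. Since $(\Lambda\tau+2\pi)/M\le\tau$, the map $T$ followed by any translation sends admissible curves to admissible curves. It acts on $\theta$ affinely, with slope $M$.

Let $(Z_n)$ be the chain with $Z_0$ distributed according to $\mu_\eps$. Its flux into the metastable set is
\[
\Phi_\eps=\mathbb{P}(Z_n\notin\Omega,\ Z_{n+1}\in\trap),
\]
which is independent of $n$.

\begin{lemma}\label{lem.entry}
For small $\eps$ we have $\Phi_\eps\ge\frac{\delta}{16}\,\eps^\sigma\,(\mu_\eps(U)-\eps)$.
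\end{lemma}

\begin{proof}
By (N), the law of $\xi$ is a mixture of the uniform law on a cube with sides parallel to the axes, with some weight $\pi_0>0$, and another probability law. Generate each $\xi_j$ by first choosing one of these two components. Put $J=\lceil L^2\rceil$ and $n=2J$. Except with probability $(1-\pi_0)^J\le\eps/2$, there is a first index $j\le J$ at which the uniform component is chosen.

Condition on $Z_0$, on the choices of component, and on all coordinates of $\xi_1,\dots,\xi_n$ except $\xi_j^\theta$. Then $Z_j$ is uniformly distributed on a horizontal segment of length $c\eps$. Consequently $Z_n$ is distributed, uniformly in $\theta$, on an admissible curve over an interval of length at least $c\eps M^J$. Cut this interval into unit intervals and a remainder of relative length at most $\eps/2$.

We have now written the law $\mu_\eps$ of $Z_n$, apart from mass at most $\eps$, as a mixture of uniform laws on admissible curves over unit intervals. The curves which meet $U$ have total weight at least $\mu_\eps(U)-\eps$.

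Take such a curve $\theta\mapsto(x(\theta),p(\theta))$. Along it $|p(\theta)-p_*-\delta P/2|\le2\tau$, so it misses $\Omega$ and $b(p(\theta))=1$. The vector $\xi_{n+1}$ is independent of the past, and $\eps|\xi_{n+1}|\le\delta\rho$ with probability at least $\frac12$. Fix such a value of $\xi_{n+1}$. Then the $p$-coordinate of $Z_{n+1}$ is within $3\delta\rho$ of $\delta P$, so it lies in $\delta N_*$. The $x$-coordinate of $Z_{n+1}$ lifts to the function
\[
\theta\mapsto m\,x(\theta)+\sin2\pi\theta+\eps\,\xi^x_{n+1}.
\]
This function is $8$-Lipschitz, and its range has length at least $2-m\tau\ge1$. It therefore takes an integer value, and is within $\delta\eps^\sigma$ of that value on a set of length at least $\delta\eps^\sigma/8$. For $\theta$ in this set, $Z_{n+1}\in\trap$.
\end{proof}

\subsection{The balance of mass}

\begin{theorem}\label{th.noise}
With the parameters chosen above, part 3 of Theorem~\ref{th.main} holds.
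\end{theorem}

\begin{proof}
Let $K=\lfloor\eps^{-2\sigma}/2\rfloor$. Apply Lemma~\ref{lem.exit} to $K$ consecutive blocks of length $n_\eps$. It shows that a chain started in $\trap$ remains in $\Omega$ for at least $K$ steps with probability at least $\frac12$. So, for the stationary chain, each of the events
\[
\{Z_j\notin\Omega,\ \ Z_{j+1}\in\trap,\ \ Z_{j+1},\dots,Z_{j+K}\in\Omega\},\qquad0\le j<K,
\]
has probability at least $\Phi_\eps/2$. These events are pairwise disjoint, so $\Phi_\eps\le2/K\le5\eps^{2\sigma}$. Comparing with Lemma~\ref{lem.entry},
\[
\mu_\eps(U)\le\eps+80\,\delta^{-1}\eps^{\sigma}=\mathcal{O}(\eps^{1/400}).
\]

Let $\nu$ be a zero-noise limit. Since $U$ is open, $\nu(U)=0$. Since $\nu$ is invariant, it is supported on the compact set
\[
\Sigma=\{y\in\T^4:\ T^ny\notin U\text{ for all }n\ge0\},
\]
which does not depend on the noise. By Theorem~\ref{th.closed}, $\mu$ is ergodic and equivalent to \leb, so $\mu(U)>0$ and almost every orbit meets $U$. Hence $\mu(\Sigma)=\leb(\Sigma)=0$.
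\end{proof}

Theorems~\ref{th.closed} and~\ref{th.noise} together prove Theorem~\ref{th.main}.

The argument does not identify the zero-noise limits. The model of Section~\ref{sec.model} suggests the average of the uniform measures on the circles $\T\times\{(0,\delta P)\}$ and $\T\times\{(0,\delta Q)\}$, but we have not proved this. We also make no claim that the dimension four or the exponent $1/400$ is optimal.

\begin{thebibliography}{99}
\bibitem{AA03} J.~F. Alves and V. Ara\'ujo. Random perturbations of nonuniformly expanding maps. \emph{Ast\'erisque} 286 (2003), 25--62.
\bibitem{ABV00} J.~F. Alves, C. Bonatti and M. Viana. SRB measures for partially hyperbolic systems whose central direction is mostly expanding. \emph{Invent. Math.} 140 (2000), 351--398.
\bibitem{AV13} J.~F. Alves and H. Vilarinho. Strong stochastic stability for non-uniformly expanding maps. \emph{Ergodic Theory Dynam. Systems} 33 (2013), 647--692.
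\bibitem{AT05} V. Ara\'ujo and A. Tahzibi. Stochastic stability at the boundary of expanding maps. \emph{Nonlinearity} 18 (2005), 939--958.
\bibitem{ASK03} D. Armbruster, E. Stone and V. Kirk. Noisy heteroclinic networks. \emph{Chaos} 13 (2003), 71--79.
\bibitem{Bak11} Y. Bakhtin. Noisy heteroclinic networks. \emph{Probab. Theory Related Fields} 150 (2011), 1--42.
\bibitem{BV96} V. Baladi and M. Viana. Strong stochastic stability and rate of mixing for unimodal maps. \emph{Ann. Sci. \'Ecole Norm. Sup.} 29 (1996), 483--517.
\bibitem{BY93} V. Baladi and L.-S. Young. On the spectra of randomly perturbed expanding maps. \emph{Comm. Math. Phys.} 156 (1993), 355--385.
\bibitem{BeV06} M. Benedicks and M. Viana. Random perturbations and statistical properties of H\'enon-like maps. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006), 713--752.
\bibitem{BK97} M. Blank and G. Keller. Stochastic stability versus localization in one-dimensional chaotic dynamical systems. \emph{Nonlinearity} 10 (1997), 81--107.
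\bibitem{CY05} W. Cowieson and L.-S. Young. SRB measures as zero-noise limits. \emph{Ergodic Theory Dynam. Systems} 25 (2005), 1115--1138.
\bibitem{FMS11} G. Froyland, R. Murray and O. Stancevic. Spectral degeneracy and escape dynamics for intermittent maps with a hole. \emph{Nonlinearity} 24 (2011), 2435--2463.
\bibitem{Gou06} S. Gou\"ezel. Decay of correlations for nonuniformly expanding systems. \emph{Bull. Soc. Math. France} 134 (2006), 1--31.
\bibitem{Kel82} G. Keller. Stochastic stability in some chaotic dynamical systems. \emph{Monatsh. Math.} 94 (1982), 313--333.
\bibitem{KL99} G. Keller and C. Liverani. Stability of the spectrum for transfer operators. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 28 (1999), 141--152.
\bibitem{Kif81} Y. Kifer. The exit problem for small random perturbations of dynamical systems with a hyperbolic fixed point. \emph{Israel J. Math.} 40 (1981), 74--96.
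\bibitem{Kif88} Y. Kifer. \emph{Random Perturbations of Dynamical Systems}. Birkh\"auser, 1988.
\bibitem{Mi20} Z. Mi. Stochastic stability for partially hyperbolic diffeomorphisms with mostly expanding and contracting centers. arXiv:2007.06243.
\bibitem{QSY25} W. Qi, Z. Shen and Y. Yi. Stochastic stability of physical measures in conservative systems. arXiv:2506.17598.
\bibitem{Sar02} O. Sarig. Subexponential decay of correlations. \emph{Invent. Math.} 150 (2002), 629--653.
\bibitem{She13} W. Shen. On stochastic stability of non-uniformly expanding interval maps. \emph{Proc. London Math. Soc.} 107 (2013), 1091--1134.
\bibitem{SvS13} W. Shen and S. van Strien. On stochastic stability of expanding circle maps with neutral fixed points. \emph{Dyn. Syst.} 28 (2013), 423--452.
\bibitem{SH90} E. Stone and P. Holmes. Random perturbations of heteroclinic attractors. \emph{SIAM J. Appl. Math.} 50 (1990), 726--743.
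\bibitem{Tak94} F. Takens. Heteroclinic attractors: time averages and moduli of topological conjugacy. \emph{Bol. Soc. Brasil. Mat.} 25 (1994), 107--120.
\bibitem{Via97} M. Viana. Multidimensional nonhyperbolic attractors. \emph{Publ. Math. IH\'ES} 85 (1997), 63--96.
\bibitem{You86} L.-S. Young. Stochastic stability of hyperbolic attractors. \emph{Ergodic Theory Dynam. Systems} 6 (1986), 311--319.
\end{thebibliography}

\end{document}
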